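\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{observation}[thm]{Observation}
\newtheorem{discussion}[thm]{}
\newtheorem*{structure}{Structure of the article}
\theoremstyle{remark}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\Bo}{\mathsf{B}}
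\renewcommand{\phi}{\varphi}

\title{The growth threshold for Eremenko's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; secondary 30D05, 30D15.}

\begin{document}

\begin{abstract}
Eremenko conjectured that every component of the escaping set of a transcendental entire function is unbounded. This is false in general, but true for functions that grow sufficiently slowly. We locate the transition. Let $\log^* r$ denote the iterated logarithm, and let $(\eps_n)$ be a positive sequence with $\eps_n/2\le\eps_{n+1}\le\eps_n$. We prove that the bound $\log M(r,f)\le r^{\eps_{\log^* r}}$ forces the conjecture to hold if and only if $\sum\eps_n<\infty$. Sufficiency comes from a theorem of Rippon and Stallard. Whenever the series diverges, we construct a function that obeys the bound and whose escaping set has a one-point component. In particular, Eremenko's conjecture fails for functions of order zero.
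\end{abstract}

\maketitle

\section{Introduction}

For a polynomial $f$ of degree at least two, the \emph{escaping set}
\[ I(f):=\{z\in\C : f^n(z)\to\infty\text{ as }n\to\infty\} \]
is a domain, and the gradient lines of its Green's function join each of its points to infinity. When critical points escape, some of these lines break, but they still reach infinity; see \cite[Appendix A]{GM93}. Eremenko \cite{Ere89} asked how much of this picture remains for a transcendental entire function. The statement that all connected components of $I(f)$ are unbounded became known as \emph{Eremenko's conjecture}.

Many of the positive results rely on a bound for the growth of $f$. If $f$ has finite order and a bounded set of singular values, then every escaping point is joined to infinity by a curve in $I(f)$ \cite{RRRS11}. The way in which such curves split at escaping critical points was described by Pardo-Sim\'on \cite{Par20}. With no assumption on singular values, Rippon and Stallard showed that $I(f)$ is connected if $f$ has order less than $1/2$ and regular growth \cite{RS12}, or if $f$ grows sufficiently slowly \cite{RS13}. Nicks, Rippon and Stallard proved the same for real functions of order less than $1/2$ with real zeros, and conjectured that $I(f)$ is connected for every function of order less than $1/2$ \cite[\S3]{NRS21}; see also the survey \cite[\S7]{BR25}.

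In the other direction, Mart\'i-Pete, Rempe and Waterman \cite{MRW25,MRW26} disproved Eremenko's conjecture. Their examples come from Arakelyan's theorem, which gives no upper bound on growth. Moreover, the bounded component is cut off by unbounded curves that an iterate maps into a bounded trapping disc. By Wiman's theorem, a function of order less than $1/2$ has no such curves.

In this paper we determine how slowly a counterexample can grow. Let $\log^*r$ be the integer $n\ge0$ for which $\exp^n(0)\le r<\exp^{n+1}(0)$, and let $M(r,f):=\max_{|z|=r}|f(z)|$.

\begin{defn}[Gauges]
A \emph{gauge} is a sequence $\eps=(\eps_n)_{n\ge0}$ of positive numbers with $\eps_n/2\le\eps_{n+1}\le\eps_n$. We write $\eps(r):=\eps_{\log^*r}$, and denote by $\mathcal G(\eps)$ the class of transcendental entire functions $f$ such that
\[ \log M(r,f)\le r^{\eps(r)}\qquad\text{for all sufficiently large }r. \]
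\end{defn}

\begin{thm}\label{thm_main}
Let $\eps$ be a gauge.
\begin{enumerate}
\item If $\sum\eps_n<\infty$, then $I(f)$ is connected and unbounded for every $f\in\mathcal G(\eps)$.
\item If $\sum\eps_n=\infty$, then there is $f\in\mathcal G(\eps)$ such that $I(f)$ has a connected component consisting of one point.
\end{enumerate}
\end{thm}

For example, the bound $\log M(r,f)\le r^{1/(\log^*r)^\alpha}$, with $\alpha>0$, implies Eremenko's conjecture exactly when $\alpha>1$. Part (a) is a short deduction from \cite[Theorem 1.1]{RS13}; our contribution is part (b). Rippon and Stallard showed that their summability condition is sharp for a stronger property, which concerns the fast escaping set \cite[Theorem 1.2]{RS13}. Their examples, however, have connected escaping sets \cite[Corollary 1.3]{RS13}. Theorem \ref{thm_main} shows that the conjecture itself breaks down at the same point. It also refutes the conjecture from \cite{NRS21} mentioned above.

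\begin{cor}\label{cor_zero}
There is a transcendental entire function of order zero for which the one-point components of the escaping set are dense in the Julia set.
\end{cor}

As in \cite{MRW25}, we find an arc $X$ that starts at an escaping point and contains a dense set of non-escaping points. Its starting point is separated from each point outside $X$ by an unbounded curve of non-escaping points. In our case all these curves are preimages of one curve $\Gamma$, longer and longer pieces of which return to a fixed disc.

The function $f$ will be a limit of polynomials with escaping critical values, and $X$ and $\Gamma$ will be limits of their rays. The main step is to compress a long piece of a ray, at a small cost in growth, until a single critical point of high multiplicity can send it to a prescribed place. The compression uses an idea from \cite[\S3]{RS13}: orbits on the negative axis can be delayed a little at each scale, and the delays add up when $\sum\eps_n=\infty$. On one invariant line, a point can never overtake its own image. We therefore switch the ray between a slow and a fast direction, which lets its inner end catch up with its outer end. The use of high-order critical points to return sets to a bounded region goes back to \cite{Bis15}, and a fixed point argument for the parameters is used in a related way in \cite{MS20}.

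\begin{structure}
In \S\ref{sec_rays} we collect the facts on rays of polynomials that we need. The compression is carried out for a real model in \S\ref{sec_real}; this is where the divergence of $\sum\eps_n$ is used. In \S\ref{sec_funnel} we insert the model into a given polynomial, and in \S\ref{sec_moves} we derive two operations on rays. Theorem \ref{thm_main} is obtained in \S\ref{sec_limit} by applying these operations infinitely often.
\end{structure}

\subsection*{Basic notation}
We write $\D_r$ for the open disc of radius $r$ about $0$, and $S^\pm(\theta):=\{z\neq0:|\arg(\pm z)|<\theta\}$. The chordal metric on $\Ch$ is denoted by $\dist$. Two points, sequences or paths are \emph{$\delta$-close} if their uniform chordal distance is less than $\delta$, and uniform convergence of sequences and paths refers to this distance. A \emph{path to infinity} is a continuous map $\gamma\colon[0,\infty)\to\C$ with $\gamma(s)\to\infty$; we put $\gamma(\infty):=\infty$, and use the same letter for its image. A \emph{lift} of $\gamma$ under $F$ is a path $\alpha$ with $F\circ\alpha=\gamma$.

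\section{Rays of polynomials}\label{sec_rays}

Until the proof of Theorem \ref{thm_main}(b) is complete, we fix a gauge with $\sum\eps_n=\infty$ and $\eps_0\le1/4$. For all large $a$,
\begin{equation}\label{eq_gauge}
\sqrt{\log a}\le\eps(a)\log a\le3\eps(r)\log r\qquad\text{whenever }r\ge a^{1/3}.
\end{equation}
The first inequality holds because $\eps_n\ge2^{-n}\eps_0$. The second is clear if $\log^*r\le\log^*a+1$; if $\log^*r=\log^*a+k$ with $k\ge2$, it follows from $\log r\ge\exp^{k-2}(a)\ge2^k\log a$. We work in the Banach space of entire functions with finite norm
\[ \|f\|:=\sup_{z\in\C}|f(z)|\exp\big(-|z|^{\eps(|z|)}\big). \]
It contains all polynomials, and convergence in norm implies locally uniform convergence.

A non-constant entire function of order less than $1/2$ has no finite asymptotic value, by Wiman's theorem \cite[Chapter 6]{Hay89}. Under such a function, every path has a lift from every preimage of its starting point, since a maximal lift that ends early must tend to infinity; see \cite[\S II.3]{Ric93}. Lifts may branch at critical points.

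\begin{lem}[Limits of lifts]\label{lem_lifts}
Let $F_k$ be entire functions that converge locally uniformly to a non-constant polynomial $F$. Let $\gamma_k$ and $\gamma$ be paths to infinity with $\gamma_k\to\gamma$ uniformly, and let $\alpha_k$ be a lift of $\gamma_k$ under $F_k$. If $(\alpha_k(0))$ is bounded, then a subsequence of $(\alpha_k)$ converges uniformly to a lift of $\gamma$ under $F$.
\end{lem}
\begin{proof}
On a compact interval $[0,S]$, the paths $\alpha_k$ are uniformly bounded, because for large $k$ they cannot cross a circle on which $|F|$ is large. They are equicontinuous there, as otherwise $F$ would be constant on a non-degenerate continuum. Finally, the $F_k$ are uniformly bounded on compact sets, so $\alpha_k(s)\to\infty$ as $s\to\infty$, uniformly in $k$. Now apply the Arzel\`a--Ascoli theorem.
\end{proof}

Let $p$ be a polynomial of degree at least two, with Green's function $g_p$ and B\"ottcher coordinate $\Bo_p$ near infinity; see \cite[\S9]{Mil06}.

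\begin{defn}[Rays, admissible polynomials]
A path to infinity $\gamma$ is a \emph{ray} of $p$ if, for large $n$, the path $\Bo_p\circ p^n\circ\gamma$ has constant argument and strictly increasing modulus. A ray, or an arc of it, is \emph{regular} if it contains no critical point of any iterate of $p$. We call $p$ \emph{admissible} if it is the square of a polynomial, has a zero of order exactly two, and has degree at least $d_0$. The absolute constant $d_0$ is fixed in \eqref{eq_d0}.
\end{defn}

Rays are possibly broken gradient lines of $g_p$, and are injective. Images and lifts of rays are rays, and each point of $I(p)$ is the starting point of at least one ray. Two rays that meet at a regular point coincide near it, as far as both are defined. For almost every $x\in I(p)$, the ray from $x$ is regular, avoids a given countable set, and does not contain $p^k(x)$ for any $k\ge1$. Indeed, these conditions exclude only countably many values of $\arg\Bo_p(p^n(x))$.

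\begin{lem}[Moving the origin]\label{lem_surgery}
Let $p$ be admissible, with $0\in I(p)$. There is a continuous family $(p_\tau)_{|\tau|\le\tau_0}$ of admissible polynomials with the same degree and leading coefficient, such that $p_0=p$ and the following hold.
\begin{enumerate}
\item For all large $n$ and all $\tau$, we have $\Bo_{p_\tau}(p_\tau^n(0))=\Bo_p(p^n(\tau))$.
\item For almost every $\tau$, the ray of $p_\tau$ from $0$ is regular and contains no non-zero critical value of any iterate of $p_\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a disc $U\subset I(p)$ about $0$ with $\sup_Ug_p<2\inf_Ug_p$ that contains no non-zero critical value of any iterate. Let $\chi_\tau$ be diffeomorphisms of $\C$, depending smoothly on small $\tau$, that equal the identity outside $U$ and $z\mapsto z+\tau$ near $0$, with $\chi_0=\mathrm{id}$.

The map $\hat p_\tau:=\chi_\tau\circ p$ is holomorphic outside $p^{-1}(U)$, and no orbit visits this set twice. Pulling back the dilatation of $\chi_\tau$ by the iterates $p^k$, $k\ge1$, gives a $\hat p_\tau$-invariant Beltrami coefficient. It has bounded support and depends continuously on $\tau$ in $L^\infty$. Integrate it by a quasiconformal map $\Psi_\tau$ with $\Psi_\tau(\tau)=0$ and $\Psi_\tau(z)=z+O(1)$ at infinity, and let $p_\tau:=\Psi_\tau\circ\hat p_\tau\circ\Psi_\tau^{-1}$; see \cite{BF14}. This is a continuous family of polynomials with the leading term of $p$. The zeros of $p_\tau$ are the images under $\Psi_\tau$ of those of $p$, with the same orders.

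Near infinity, $\Bo_{p_\tau}\circ\Psi_\tau=\Bo_p$. Moreover, $\hat p_\tau^n=p^n$ on any ray of $p$ that starts in $U$. This gives (a). Each critical value of an iterate of $\hat p_\tau$ is a critical value of an iterate of $p$, or lies on the orbit of $\tau$. So (b) follows from the remark before the lemma.
\end{proof}

\begin{observation}[Making rays regular]\label{obs_regular}
Let $f_k\to f$ be polynomials of the same degree, and let $x_k\to x\in I(f)$. Then the orbit of $x_k$ under $f_k$ converges uniformly to that of $x$ under $f$. Any rays of $f_k$ from $x_k$, parametrised by potential, have a subsequence that converges uniformly to a ray of $f$ from $x$; apply Lemma \ref{lem_lifts} to a high iterate.

Consequently, let $f$ be admissible, and let finitely many points of $I(f)$ be given, the first of which is $0$. Then there are admissible $f_k\to f$ of the same degree, with \emph{regular} rays that converge uniformly to \emph{some} rays of $f$ from the given points. The first of these regular rays can be taken to start at $0$ and to satisfy Lemma \ref{lem_surgery}(b).
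\end{observation}

\section{Compression along the real axis}\label{sec_real}

Our model is built from the cubic
\[ P(z):=z+z(z+1)^2=z^3+2z^2+2z. \]
It is an increasing bijection of $\R$, with a repelling fixed point at $0$ and a parabolic fixed point at $-1$. Orbits that leave $0$ to the right grow rapidly, while those that leave to the left are held up at $-1$.

\begin{lem}[The slow direction]\label{lem_channel}
There is $C_0\ge1$ such that, for every $t\ge1$, the inverse of $P^t|_\R$ extends holomorphically to $\D_{1/4}\cup S^-(\omega_t)$, where $\omega_t:=(t+2)^{-C_0}$.
\end{lem}
\begin{proof}
The critical values of $P$ are $(-20\pm4\sqrt2\,i)/27$, so the real inverse of $P$ extends to $\D_{1/4}\cup S^-(1/4)$. It maps $\D_{1/4}$ into itself, since $|P(z)|>|z|$ for $|z|=1/4$. The map $G(u):=\log(-P^{-1}(-e^u))$ is univalent for $|\Ima u|<1/4$. By Koebe's theorem, $G''/G'$ is bounded for $|\Ima u|\le1/8$.

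Put $\hat P(x):=-P(-x)$. For $x>0$,
\[ \frac{x\hat P'(x)}{\hat P(x)}=1-\frac{2x(1-x)}{1+(1-x)^2}. \]
This is at least $1$ for $x\ge1$, and at least $e^{-4x(1-x)}$ for $x<1$. Let $(x_i)$ be an orbit of $\hat P$ in $(0,1)$. While $x_i\le1/2$ we have $x_{i+1}\ge5x_i/4$, and afterwards $(1-x_{i+1})^{-1}\ge(1-x_i)^{-1}+1/2$. Hence $\sum_{i<t}x_i(1-x_i)\le5/2+2\log(t+2)$. It follows that $(G^k)'\le e^{10}(t+2)^8$ on $\R$ for all $k\le t$.

For real $u,v$ with $|v|<\omega_t$, let $e_k:=|G^k(u+iv)-G^k(u)|$. As long as $e_k\le1/8$, we have $e_{k+1}\le G'(G^k(u))\,e_k\exp(Ce_k)$, with an absolute constant $C$. If $C_0$ is large, induction gives $e_k\le2e^{10}(t+2)^8\omega_t\le1/8$ for all $k\le t$. Thus $G^t$ is defined for $|\Ima u|<\omega_t$.
\end{proof}

We now fix
\begin{equation}\label{eq_d0}
\theta:=\omega_1/2\qquad\text{and an even integer}\qquad d_0\ge200/\theta.
\end{equation}

\begin{observation}[Inverse branches on sectors]\label{obs_sector}
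(a) Let $Y$ be a polynomial with non-negative coefficients and $Y(0)=0$, with no zeros in the right half-plane. In that half-plane, $\log Y$ is injective because $\Rea(Y'/Y)>0$. Pairing conjugate zeros shows that $|\Ima\log Y(z)|\ge|\arg z|$ there. Hence the inverse of $Y|_{(0,\infty)}$ extends to $S^+(\pi/2)$ and does not increase $|\arg|$.

(b) Let $H$ be an inverse branch of a polynomial, written in logarithmic coordinates and defined on a subdomain of a horizontal strip of height at most $2\pi$. Then $e^H$ is injective. By Koebe's one-quarter theorem, $|H'(\zeta)|\le4\pi/\rho$ whenever $H$ is defined on the disc of radius $\rho$ about $\zeta$.
\end{observation}

\begin{discussion}[Blocks]\label{dis_blocks}
Fix $d\ge d_0$ and a number $a_1$, which is assumed throughout to be sufficiently large in terms of $d$ and the gauge. Suppose that some of the indices $j\ge2$ have been declared \emph{idle}. Start with $\Phi_0:=\mathrm{id}$, $D_0:=1$ and $A_0:=\kappa_0:=0$. Given $a_j$, put $A_j:=\log a_j$, $\eta_j:=\eps(a_j)/100$ and
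\[ t_j:=\begin{cases}0&\text{if $j$ is idle,}\\ \big\lfloor\min\{D_{j-1}^{1/C_0},\,\eta_jA_j\}\big\rfloor&\text{otherwise.}\end{cases} \]
Let $b_j:=2^{-t_j}a_j$, $B_j:=\log b_j$, and
\[ Z_j(z):=b_jP^{t_j}(z/a_j),\qquad\Phi_j:=\Phi_{j-1}\circ Z_j,\qquad D_j:=\deg\Phi_j=3^{t_j}D_{j-1}. \]
The leading term of $\Phi_j$ is $(e^{-\kappa_j}z)^{D_j}$, where $\kappa_j:=A_j-3^{-t_j}(B_j-\kappa_{j-1})$. Finally, define $a_{j+1}$ by
\[ A_{j+1}:=dD_{j-1}(B_j-\kappa_{j-1}+1). \]
The block $Z_j$ is tangent to the identity at $0$ and maps $[-a_j,0]$ onto $[-b_j,0]$. It is the identity if $j$ is idle. Since $B_j\ge0.99A_j$, induction gives $0\le\kappa_j\le A_j$ and
\begin{equation}\label{eq_scales}
\tfrac12dD_{j-1}A_j\le A_{j+1}\le dD_{j-1}(A_j+1)\le a_j,\qquad\eta_{j+1}\ge\eta_j/2,\qquad D_j\le a_j^{3\eta_j}.
\end{equation}
For the last inequality, note that $\eta_jA_j$ at least doubles at each step. In particular, $\eta_jA_j$ is large, and $t_j\ge1$ unless $j$ is idle. Also $\log^*a_{j+1}\le\log^*a_j+1$, and therefore
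\begin{equation}\label{eq_diverge}
\sum\eta_j=\infty.
\end{equation}
As $|P(z)|\ge2|z|$ for $|z|\ge3$, we have $|\Phi_j(z)|\ge|z|$ for $|z|\ge3a_j$. Factorising $\Phi_j$, we obtain
\begin{equation}\label{eq_monomial}
|\log\Phi_j(z)-D_j(\log z-\kappa_j)|\le6/a_j\qquad\text{for }|z|\ge a_j^3.
\end{equation}
\end{discussion}

\begin{discussion}[The terminal block]\label{dis_terminal}
We stop the recursion at an index $\nu$, to be chosen. Write $a:=a_\nu$, $A:=A_\nu$, $t:=\lfloor\eta_\nu A\rfloor$, $b:=2^{-t}a$ and $B:=\log b$. Let $m$ be the least odd integer with $m\ge A^{C_0+3}$. For a parameter $c\in[b/4,b/2]$, define
\[ Z(z):=bP^t(z/a),\qquad Q(z):=z(1+z/c)^m,\qquad L:=Q\circ Z,\qquad\Phi:=\Phi_{\nu-1}\circ L. \]
All these polynomials have non-negative coefficients. For $x\ge0$, as long as the denominators are positive,
\[ P(x)\le\frac{2x}{1-x},\qquad Z_j(x)\le\frac{x}{1-x/b_j},\qquad Q(x)\le\frac{x}{1-mx/c}, \]
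and $Z$ satisfies the same bound as $Z_j$, with $b$ in place of $b_j$. These bounds can be composed. For $Y_j:=Z_j\circ\dots\circ Z_{\nu-1}\circ L$, where $1\le j\le\nu$, they give
\begin{equation}\label{eq_tail}
|Y_j(z)-z|\le Y_j(|z|)-|z|\le2|z|^2/\sqrt{a_j}\qquad\text{for }|z|\le\sqrt{a_j}/2.
\end{equation}
Here $Y_1=\Phi$ and $Y_\nu=L$. Similarly, $|Z_j(z)-z|\le|z|/3$ for $|z|\le b_j/4$. By monotonicity,
\begin{equation}\label{eq_lower}
|Z_j(\pm x)|\ge\min\{x,b_j\}/6\qquad\text{for }x>0.
\end{equation}
\end{discussion}

\begin{lem}[Growth]\label{lem_growth}
For $r\ge2$, we have $\log M(r,\Phi)\le3r^{\eps(r)/8}\log r$.
\end{lem}
\begin{proof}
If $0\le j<\nu$ and $1\le r\le a_{j+1}^{1/3}$, then by \eqref{eq_tail},
\begin{equation}\label{eq_degree}
M(r,\Phi)\le\Phi_j(2r)\le2(2r)^{D_j}.
\end{equation}
Take the least such $j$. Either $j=0$, or $r\ge a_j^{1/3}$; so $D_j\le r^{\eps(r)/8}$ by \eqref{eq_scales} and \eqref{eq_gauge}. If $r>a^{1/3}$, use instead that $\deg\Phi\le ma^{3\eta_\nu}\le a^{4\eta_\nu}\le r^{\eps(r)/8}$.
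\end{proof}

The real model consists of the two maps
\[ V_\pm(v):=d\log|\Phi(\pm e^v)|. \]
The map $V_+$ is increasing on $\R$. By \eqref{eq_tail}, $V_-$ is increasing on $(-\infty,A/3]$, which contains $A_1,\dots,A_{\nu-1}$. The next estimates hold regardless of the choices made at indices above $j$.

\begin{lem}[One step of the model]\label{lem_step}
Let $1\le j<\nu$.
\begin{enumerate}
\item $V_-(A_j)\le A_{j+1}$. If $j$ is idle, then also $V_+(A_j)\le A_{j+1}$.
\item If $4A_{j-1}\le v\le A_j$, then $V_\pm(v)\ge dD_{j-1}(\min\{v,B_j\}-\kappa_{j-1}-3)$.
\item If $t_j=\lfloor\eta_jA_j\rfloor$ and $v\ge(A_j+B_j)/2$, then $V_+(v)\ge40A_{j+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\Phi=\Phi_{j-1}\circ Z_j\circ Y_{j+1}$. For $0<x\le a_j$, the ratio $|Y_{j+1}(\pm x)|/x$ differs from $1$ by at most $1/a_j$, by \eqref{eq_tail}. For the minus sign it is at most $1$, since none of the factors of $Y_{j+1}$ moves a point of $[-a_j,0]$ away from $0$. Thus $|Y_j(-a_j)|\le b_j$, and $Y_j(a_j)\le b_j+1$ if $j$ is idle. In (b), \eqref{eq_lower} gives $\log|Y_j(\pm e^v)|\ge\min\{v,B_j\}-2$. In (c),
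\[ Y_j(e^v)\ge b_jP^{t_j}(2^{-t_j/2})\ge P^{\lfloor t_j/2\rfloor}(1)\ge a_j^{50}, \]
because $P(1)=5$, $P(x)\ge x^3$ and $t_j\ge\sqrt{A_j}/100-1$. In each case the assertion follows from \eqref{eq_monomial} for $\Phi_{j-1}$, together with \eqref{eq_scales}.
\end{proof}

Let $\ast_j:=+$ if $j$ is idle, and $\ast_j:=-$ otherwise.

\begin{prop}[Compression]\label{prop_compression}
One can choose the idle indices and integers $q$ and $\nu=3q+2$ so that all $j$ with $q<j<\nu$ are idle,
\begin{equation}\label{eq_wait}
(2dD_q)^qA_1\le A/8,
\end{equation}
and the following holds for every $c$. For $j<\nu$, the composition $V_{\ast_j}\circ\dots\circ V_{\ast_1}$ is at most $A_{j+1}$ on $[4,A_1]$. For $j=\nu-1$, it maps $[4,A_1]$ into $[(A+B)/2,A]$.
\end{prop}
\begin{proof}
The upper bounds hold for any choice, by Lemma \ref{lem_step}(a). It remains to bound from below the sequence given by $w_1:=4$ and $w_{j+1}:=V_{\ast_j}(w_j)$. All our bounds will come from Lemma \ref{lem_step}, so later choices do not affect them.

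Say that we have reached \emph{lag} $k\ge0$ if, for some $j_0\ge2$, the status of the indices below $j_0+k$ has been decided, no two consecutive ones are idle, and
\[ w_{j_0+k}\ge40A_{j_0-1}. \]
Applying Lemma \ref{lem_step}(b) repeatedly with $j=1$, we reach some lag with $j_0=2$ and no idle index. We show how to reduce the lag. Define
\begin{equation}\label{eq_u}
u_{j_0}:=40A_{j_0-1},\qquad u_{j+1}:=dD_{j-1}(\min\{u_j,B_j\}-\kappa_{j-1}-3),
\end{equation}
and $\mu_j:=u_j/A_{j-1}$. Then $u_j\le A_j$. If $u_j>B_j$, then
\begin{equation}\label{eq_caught}
A_{j+1}-u_{j+1}=4dD_{j-1}\le8A_{j+1}/A_j,
\end{equation}
and in particular $\mu_{j+1}\ge40$. If $u_j\le B_j$ and $\mu_j\ge32$, then by \eqref{eq_scales},
\begin{equation}\label{eq_lead}
\mu_{j+1}\ge\tfrac45\,3^{t_{j-1}}\mu_j\qquad\text{and}\qquad\frac{u_{j+1}}{A_{j+1}}\ge\frac{u_j}{A_j}\Big(1-\frac2{\mu_j}\Big)\frac{A_j}{B_j+1}.
\end{equation}
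Hence $\mu_j\ge32$ for as long as no two consecutive indices are idle, and Lemma \ref{lem_step}(b) gives $w_{j+k}\ge u_j$.

\begin{Claim}
Suppose that the recursion in \ref{dis_blocks} is continued forever with no further idle index. Then $t_j=\lfloor\eta_jA_j\rfloor$ and $u_j\ge(A_j+B_j)/2$ for all large $j$.
\end{Claim}
\begin{proof}[Proof of claim]
We have $D_j\to\infty$, and $\eta_jA_j\ge D_{j-2}\log D_{j-1}$ by \eqref{eq_scales}. Thus $t_j/\log D_{j-1}\to\infty$, and so $\log D_j/\log D_{j-1}\to\infty$. It follows that
\[ \log A_j\le\log A_1+\sum_{i\le j-2}\log(2dD_i)=o(\log D_{j-1}), \]
which proves the first assertion. By \eqref{eq_diverge}, we now have $\sum t_j/A_j=\infty$, and hence $\prod A_j/(B_j+1)=\infty$.

If $u_j\le B_j$ for all large $j$, then \eqref{eq_lead} shows that $\mu_j$ grows geometrically and that $u_j/A_j\to\infty$. This is impossible, so $u_j>B_j$ for arbitrarily large $j$. For such $j$, \eqref{eq_caught} gives $u_{j+1}\ge(A_{j+1}+B_{j+1})/2$, because $\eta_{j+1}A_j\ge\eta_1A_1/2$ is large. The second assertion follows by induction.
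\end{proof}

Suppose that $k\ge1$. Take $j>j_0+k$ as in the claim. Declare $j+k$ idle, and the undecided indices below it not idle. This does not change $u_j$ or $t_j$. By Lemma \ref{lem_step}(c),
\[ w_{j+k+1}=V_+(w_{j+k})\ge40A_{j+1}. \]
So we have reached lag $k-1$, with $j+2$ in place of $j_0$.

Once the lag is $0$, take $q>j_0$ as in the claim, and put $\nu:=3q+2$. Declare the undecided indices up to $q$ not idle, and those strictly between $q$ and $\nu$ idle. Continue the recursion \eqref{eq_u}, and let $\ell_j:=A_j-u_j$. For $q<j<\nu$,
\[ \ell_{j+1}=dD_q(\ell_j+4)\qquad\text{and}\qquad A_{j+1}\ge dD_q(A_j-A_q). \]
Here $\ell_j\ge4d^{j-q}$ and $A_j\ge(d/2)^{j-q}A_q$. Starting from \eqref{eq_caught}, we obtain $\ell_j/A_j\le16/A_q$ for $q<j\le\nu$. In particular, Lemma \ref{lem_step}(b) still applies, and $w_\nu\ge A-\ell_\nu$. Finally, \eqref{eq_scales} gives
\[ (dD_q/2)^{2q+1}A_1\le A\le a_q^{2q+3}\le e^{a_q}. \]
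The first inequality implies \eqref{eq_wait}. The upper bound implies $\eta_\nu\ge\eta_q/4$. Since $\eta_qA_q$ is large, $\ell_\nu\le16A/A_q\le(A-B)/2$.
\end{proof}

From now on, $\Phi$ is defined using these choices, and we put
\[ \Lambda:=A^2. \]
The last part of the next proposition shows that errors of size $\Lambda$ become harmless when they are pulled back past the multiple zero of $L$.

\begin{prop}[Inverse branches]\label{prop_branches}
There are univalent maps $H_+$, $H_-$ and $\Theta$, real and increasing on the real axis, with the following properties.
\begin{enumerate}
\item $H_+$ is defined for $|\Ima\zeta|<\pi/2$, and satisfies $\Phi(e^{H_+(\zeta)})=e^\zeta$ and $|\Ima H_+(\zeta)|\le|\Ima\zeta|$.
\item $H_-$ is defined for $|\Ima\zeta|<\theta$ and $\Rea\zeta<A/3-1$, and satisfies $\Phi(-e^{H_-(\zeta)})=-e^\zeta$ and $\Rea H_-<A/3$.
\item $\Theta$ is defined for $|\Ima\zeta|\le\Lambda$, and satisfies $L(-e^{\Theta(\zeta)})=e^\zeta$ and $|\Theta'|\le1/\Lambda$. Moreover, $\Theta(\R)\supset[(A+B)/2,\infty)$ and $Z(-e^{\Theta(\log2c)})=-2c$.
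\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows by applying Observation \ref{obs_sector}(a) to $P$ and $Q$.

For (b), we show by induction that the real inverse of $\Phi_j$ extends to $S^-(\theta)$. This holds for $j=1$, since $t_1=1$, and idle indices need no argument. Let $j\ge2$ be not idle. Suppose that $w\in S^-(\theta)$ and that $z:=\Phi_{j-1}^{-1}(w)$ satisfies $|z|\ge b_j/4$. Then $|w|>M(a_{j-1}^3,\Phi_{j-1})$ by \eqref{eq_monomial}. So \eqref{eq_monomial} applies along the lift of the circular arc from $-|w|$ to $w$, and gives
\[ |\arg(-z)|<2\theta/D_{j-1}\le\omega_{t_j}. \]
The last inequality holds because $t_j\le D_{j-1}^{1/C_0}$. By Lemma \ref{lem_channel}, $Z_j^{-1}$ is therefore defined on $\Phi_{j-1}^{-1}(S^-(\theta))$, which completes the induction. If $|w|<a^{1/3}/e$, then also $|\Phi_{\nu-1}^{-1}(w)|<a^{1/3}/e$. On this disc, $L$ has an inverse close to the identity, by \eqref{eq_tail}.

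For (c), write $w=-c(1+e^\xi)$, where $|\Ima\xi|<\pi/2$. Since $m$ is odd, $Q(w)=e^\zeta$ with
\[ \zeta=\log c+m\xi+\log(1+e^\xi). \]
We have $\Rea(d\zeta/d\xi)\ge m$ and $|\Ima\zeta|\ge m|\Ima\xi|$. So $\xi$ is a univalent function of $\zeta$ for $|\Ima\zeta|<m\pi/2$. The same is true of $\log(-w)$, whose derivative with respect to $\zeta$ has modulus at most $1/m$. For $|\Ima\zeta|\le\Lambda$ we get $|\arg(-w)|\le\Lambda/m\le\omega_t/2$, since $\omega_t\ge A^{-C_0}$. Thus we may define $\Theta(\zeta):=\log(-Z^{-1}(w))$. By Observation \ref{obs_sector}(b), $|\Theta'|\le8\pi/(m\omega_t)\le1/\Lambda$.

As $\zeta$ runs through $\R$, the point $w$ runs through $(-\infty,-c)$, and $\zeta=\log2c$ corresponds to $w=-2c$. It remains to note that
\begin{equation}\label{eq_plateau}
b/2<|Z(-e^v)|\le b\qquad\text{for }(A+B)/2\le v\le A.
\end{equation}
Indeed, $|P^{\lceil t/2\rceil}(-2^{-t/2})|\ge1/6$ as in \eqref{eq_lower}, the orbit of $-1/6$ tends to $-1$, and $t$ is large.
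\end{proof}

The maps $v\mapsto H_\pm(v/d)$ invert $V_\pm$. By Observation \ref{obs_sector}(b), \eqref{eq_d0} and \eqref{eq_tail},
\begin{equation}\label{eq_lip}
|H_\pm(0)|\le1,\qquad\text{and}\qquad|H_\pm'(\zeta)|\le8\pi/\theta\le d/5\quad\text{for }|\Ima\zeta|\le\theta/2,
\end{equation}
where for $H_-$ we also require $\Rea\zeta\le A/4$.

\section{Perturbations that funnel a ray}\label{sec_funnel}

We now precompose a given polynomial with $\Phi$. One of its rays will follow the model of \S\ref{sec_real} and arrive near the multiple zero of $L$. The others will leave in the positive direction.

\begin{discussion}[The perturbed polynomials]\label{dis_setup}
Let $p$ be admissible, of degree $d$. Suppose that we are given finitely many regular rays of $p$, not necessarily distinct, at least one of which starts at $0$. One of them, $\gamma$, is called \emph{active}, and the others \emph{passive}. We parametrise each ray $\sigma$ so that $g_p(\sigma(s))=g_p(\sigma(0))+s$. We are also given $y_0\in\C$, $T>0$ and $\delta>0$.

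With $p_\tau$ as in Lemma \ref{lem_surgery}, and for parameters $|\tau|\le\tau_1$ and $|y-y_0|\le1$, put
\[ L_y(z):=L(z-y),\qquad F(w):=p_\tau(y+\Phi_{\nu-1}(w)),\qquad f:=F\circ L_y. \]
Thus $f(z)=p_\tau(y+\Phi(z-y))$. The constants below are chosen in the order
\[ v_0,\quad r_1,\quad R,\quad T^*,\quad\tau_1,\quad N,\quad a_1. \]
The radius $\tau_1$ is sufficiently small, and $v_0$, $R$, $T^*$, $N$, $a_1$ are sufficiently large, in terms of the data and the earlier constants. All estimates are uniform in $(\tau,y)$.

By \eqref{eq_tail}, we have $f\to p_\tau$ and $F\to p_\tau(y+\cdot\,)$ locally uniformly as $a_1\to\infty$. Since $f$ is a square, it is admissible by Hurwitz's theorem. By Lemma \ref{lem_growth} and \eqref{eq_gauge}, we have $\log M(r,f)\le r^{\eps(r)}/2$ for all $r$ beyond a radius that does not depend on $a_1$. Hence we may assume that
\begin{equation}\label{eq_norm}
\|f-p\|<\delta.
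\end{equation}
This argument is unaffected by a fixed linear change of coordinates, which at most doubles $\eps(r)$ for large $r$. Such a change is also bi-Lipschitz in the chordal metric. So we shall assume that $p$ is monic.

On a half-plane $\Rea\zeta\ge v_0$ there is a univalent map $\Pi$ with
\begin{equation}\label{eq_Pi}
p_\tau(y+e^{\Pi(\zeta)})=y+e^\zeta\qquad\text{and}\qquad\Pi(\zeta)=\zeta/d+O(e^{-\Rea\zeta/d}).
\end{equation}
The error term and its derivative are $O(e^{-\Rea\zeta/d})$, and less than $1/(2d)$ if $v_0$ is large. Put $r_1:=2e^{v_0}$; these constants depend only on $p$ and $y_0$. Choose $R\ge r_1+|y_0|+1$ so that all points outside $\D_R$ are $\delta/4$-close to $\infty$. Choose $T^*>T+2$ so that $g_p(\sigma(T^*-1))>1+\sup_{\D_R}g_p$ for each of our rays $\sigma$. Then, for $|z|\le R$ and $|w|\le r_1$,
\begin{equation}\label{eq_far}
\log|f^N(z)-y|,\ \ \log|f^{N-1}(F(w))-y|\ <\ d^Ng_p(\sigma(T^*))-1.
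\end{equation}

Let $\sigma$ be any of our rays. Since it is regular, there is a univalent function $\beta$ on a simply connected neighbourhood of $\sigma([0,T^*])$ with $\Rea\beta=g_p$ that is real on $\sigma$. For a large fixed $N_0$ and some real $\vartheta$, we have $\Bo_p\circ p^{N_0}=\exp(d^{N_0}\beta+i\vartheta)$. The same formula for $p_\tau$ defines functions $\beta_\tau$ that depend continuously on $\tau$, with $\beta_0=\beta$. Once $N$ and then $a_1$ are large, there is a branch $E_\sigma$ of $\log(\pm(f^N-y))$ on this neighbourhood, continuous in the parameters, such that
\begin{equation}\label{eq_E}
|E_\sigma-d^N\beta_\tau|\le4.
\end{equation}
We take the minus sign for the active ray and the plus sign for the passive ones.

Thus $d^{-N}E_\sigma$ is as close to $\beta$ as we wish. After shrinking the neighbourhood it is univalent, and its inverse is as close as we wish to $\beta^{-1}$, in $C^1$, on a fixed neighbourhood of $\beta(\sigma([0,T^*]))$. Near $\sigma$, the iterates of $p_\tau$ tend to infinity uniformly in $\tau$. So we may assume that
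\begin{equation}\label{eq_orbit}
\dist\big(f^i(E_\sigma^{-1}(\zeta)),\,p^i(\sigma(s))\big)<\delta/2\qquad(0\le i\le N)
\end{equation}
whenever $s\le T^*$ and $|\zeta-d^Ng_p(\sigma(s))|\le1$. We may also assume that $p^i(\sigma)$ lies outside $\D_R$ for $i\ge N$, and that
\begin{equation}\label{eq_levels}
v_0+4+\log2R\le d^Ng_p(\sigma(0))<d^Ng_p(\sigma(T^*))\le A_1.
\end{equation}
\end{discussion}

\begin{lem}[An invariant ray]\label{lem_invariant}
The polynomial $f$ has a regular ray $\Ray$ with $f(\Ray)\subset\Ray$, depending continuously on $(\tau,y)$. In the coordinate $\zeta=\log(z-y)$, it is a graph over $[v_0,\infty)$ whose height and slope are at most $\min\{1,Ce^{-\Rea\zeta/d}\}$, where $C$ depends only on $p$ and $y_0$. The curve $L_y(\Ray)$ joins $\D_{r_1}$ to infinity within $S^+(1)$.
\end{lem}
\begin{proof}
The map $h:=H_+\circ\Pi$ represents a branch of $f^{-1}$ on the half-strip $\Sigma:=\{\Rea\zeta\ge v_0,\ |\Ima\zeta|\le1\}$. By \eqref{eq_lip}, \eqref{eq_Pi} and Koebe's distortion theorem for $H_+$,
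\[ \Rea h(\zeta)\le\tfrac12\Rea\zeta,\qquad|\Ima h(\zeta)|\le\tfrac12|\Ima\zeta|+Ce^{-\Rea\zeta/d}, \]
and $|\arg h'(\zeta)|\le C(|\Ima\zeta|+e^{-\Rea\zeta/d})$.

The leading coefficient of $f$ is positive. So near infinity $f$ has an invariant ray whose height and slope in the $\zeta$-plane tend to zero. Extend it by applying $h$ repeatedly, for as long as it stays in $\Sigma$. A point $\zeta_0$ on the extension has an orbit $\zeta_1,\zeta_2,\dots\in\Sigma$, with $h(\zeta_{i+1})=\zeta_i$, whose real parts at least double at each step. Summing the estimates along this orbit shows that the height and slope at $\zeta_0$ are $O(e^{-\Rea\zeta_1/d})$. If $v_0$ is large, they are less than $1$, and the extension reaches $\Rea\zeta=v_0$. The resulting ray is regular, because it is obtained from holomorphic inverse branches. The last assertion follows from \eqref{eq_tail} and Observation \ref{obs_sector}(a), since $L(e^{h(\zeta)})=\Phi_{\nu-1}^{-1}(e^{\Pi(\zeta)})$.
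\end{proof}

\begin{discussion}[Passive rays]\label{dis_passive}
Let $\sigma$ be passive. For $0\le s\le T^*$, let $\tilde\sigma(s)$ be the image under $E_\sigma^{-1}$ of the point of the graph in Lemma \ref{lem_invariant} with real part $d^Ng_p(\sigma(s))$. This is a regular arc of a ray of $f$. It depends continuously on $(\tau,y)$, and is as close to $\sigma|_{[0,T^*]}$ in $C^1$ as we wish. By \eqref{eq_orbit} and \eqref{eq_levels}, the orbit of $\tilde\sigma(s)$ is $\delta$-close to that of $\sigma(s)$.

Every ray of $f$ from $\tilde\sigma(0)$ begins with this arc, and its image under $f^N$ runs along $\Ray$. By \eqref{eq_far}, the remainder of the ray lies outside $\D_R$. So \emph{every} ray of $f$ from $\tilde\sigma(0)$, suitably parametrised, is $\delta$-close to $\sigma$.
\end{discussion}

We have little control over the far part of such a ray, but the following crude bounds will suffice. Call a path $\alpha$ a \emph{pre-ray} if $F\circ\alpha$ is a ray of $f$. For instance, $L_y$ maps rays to pre-rays.

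\begin{lem}[Pre-rays]\label{lem_prerays}
Let $\alpha$ be a pre-ray.
\begin{enumerate}
\item Along any subarc outside $\D_{r_1}$, the argument of $\alpha$ varies by less than $3\pi$.
\item Once $|\alpha|\ge a$, the modulus of $\alpha$ is strictly increasing.
\item Suppose that $\alpha([S,\infty))$ lies outside $\D_{r_1}$, and that $\lambda$ is a continuous logarithm of $\alpha$ there with $|\lambda(S)|\le A/2$. For every real $u_S$ with $|u_S|\le A/2$, there is an increasing homeomorphism $u\colon[S,\infty)\to[u_S,\infty)$ with $|\lambda-u|\le3A$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $F$ is locally injective along $L_y(\Ray)$, and maps this curve into the regular ray $\Ray$. Hence a subarc of $\alpha$ outside $\D_{r_1}$ is either contained in $L_y(\Ray)$ or disjoint from it. As $L_y(\Ray)\subset S^+(1)$, this proves (a).

We have $|L(z)|\ge|z|$ for $|z|\ge3a$, and $|F(w)-y|\ge|w|^2$ for $|w|\ge a/2$. Therefore
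\begin{equation}\label{eq_outside}
|f^i(F(w))-y|\ge|w|^{2^{i+1}}\qquad\text{for }|w|\ge a/2\text{ and }i\ge0.
\end{equation}
So $g_f\circ F$ is, up to a constant, the logarithmic potential of a positive measure on $\overline{\D}_{a/2}$. Its gradient has positive radial component for $|w|\ge a$, and $\alpha$ is a gradient line. This proves (b).

For (c), let $u$ increase from $u_S$ to $A$ until $\Rea\lambda$ first reaches $A$, and put $u:=\Rea\lambda$ afterwards.
\end{proof}

\begin{prop}[The funnel]\label{prop_funnel}
Let $n:=N+\nu-1$. For a suitable choice of $c$, there are numbers $u_0<-2\Lambda$ and $u^*>2\Lambda$, and an increasing homeomorphism $\phi\colon[u_0,\infty)\to[0,\infty)$, all independent of $(\tau,y)$, with the following properties. There is a univalent map $\psi$ on the closed Euclidean $\Lambda$-neighbourhood $\mathcal N$ of $[u_0,u^*]$, depending continuously on $(\tau,y)$, such that $L_y\circ f^n\circ\psi=\exp$ and:
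\begin{enumerate}
\item $|\phi(u)-T|<\delta$ for $|u|\le\Lambda$, and $\phi(u^*-\Lambda)\ge T^*-1$.
\item If $u\in[u_0,u^*]$ and $|\zeta-u|\le\Lambda$, then $|E_\gamma(\psi(\zeta))-d^Ng_p(\gamma(\phi(u)))|\le1$, and $f^i(\psi(\zeta))$ is $\delta$-close to $p^i(\gamma(\phi(u)))$ for $0\le i\le n$.
\item Let $\lambda$ be a path, and let $u$ be a continuous non-decreasing function with initial value in $[u_0,u^*]$ and $|\lambda-u|\le\Lambda$. Then every lift of $e^\lambda$ under $L_y\circ f^n$ that has the same starting point as $\psi\circ\lambda$ equals $\psi\circ\lambda$ while $u\le u^*$, and is $\delta$-close to $\gamma\circ\phi\circ u$ throughout.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V:=V_{\ast_{\nu-1}}\circ\dots\circ V_{\ast_1}$. By Proposition \ref{prop_compression} and \eqref{eq_plateau}, the map
\[ c\mapsto\tfrac12\big|Z\big(-\exp V(d^Ng_p(\gamma(T)))\big)\big| \]
sends $[b/4,b/2]$ continuously into itself. Let $c$ be a fixed point, so that $\Theta(\log2c)=V(d^Ng_p(\gamma(T)))$. Define $u_0$ and $u^*$ by
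\[ \Theta(u_0)=V(d^Ng_p(\gamma(0))),\qquad\Theta(u^*)=V(d^Ng_p(\gamma(T^*))). \]
For $u\ge u_0$, consider the backward orbit in the model,
\[ v_\nu(u):=\Theta(u),\qquad v_j(u):=H_{\ast_j}(v_{j+1}(u)/d). \]
It is always defined for $j>q$, since the signs there are positive. By \eqref{eq_lip} and \eqref{eq_levels}, we have $d^Ng_p(\gamma(0))\le v_j\le v_{j+1}$. So the orbit is defined for all $j\ge1$ as long as $v_{q+1}(u)\le A/4$. This includes the range $u\le u^*$, where $v_{q+1}\le A_{q+1}$.

Define $\phi$ on $[u_0,u^*]$ by $d^Ng_p(\gamma(\phi(u)))=v_1(u)$, and extend it to a homeomorphism onto $[0,\infty)$. It takes the values $0$, $T$, $T^*$ at $u_0$, $\log2c$, $u^*$, and its Lipschitz constant on $[u_0,u^*]$ is at most $d^{-N}/\Lambda$. Since $0<\log2c\le\Lambda$, this gives (a) and the bounds on $u_0$ and $u^*$.

Next we shadow the model. At step $j$, use the coordinate $\zeta$ given by $z=y+\ast_je^\zeta$. By \eqref{eq_Pi}, there is an inverse branch of $z\mapsto p_\tau(y+z)$ that sends $y+\ast_{j+1}e^\zeta$ to $\ast_je^{\Pi_j(\zeta)}$, where $\Pi_j$ is univalent and $|\Pi_j(\zeta)-\zeta/d|\le4/d$. Here we put $\ast_\nu:=-$. Then $H_{\ast_j}\circ\Pi_j$ represents a branch of $f^{-1}$. Define
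\[ \zeta_\nu:=\Theta(\zeta),\qquad\zeta_j:=H_{\ast_j}(\Pi_j(\zeta_{j+1})). \]
If $|\zeta-u|\le\Lambda$, then
\begin{equation}\label{eq_shadow}
|\zeta_j-v_j(u)|\le1
\end{equation}
for all $j>q$, and for all $j\ge1$ if $v_{q+1}(u)\le A/4$. Indeed, this holds for $j=\nu$ because $|\Theta'|\le1/\Lambda$. If it holds for $j+1$, then $|\Pi_j(\zeta_{j+1})-v_{j+1}/d|\le5/d\le\theta/2$, and \eqref{eq_lip} gives it for $j$.

Recall that $\ast_1=-$, and put $\psi(\zeta):=E_\gamma^{-1}(\zeta_1)$ for $\zeta\in\mathcal N$. This is a composition of univalent maps, and $L_y\circ f^n\circ\psi=\exp$. Part (b) follows from \eqref{eq_shadow}, \eqref{eq_orbit} and \eqref{eq_levels}.

Let $z(s)$ be a lift as in (c). A lift along a holomorphic inverse branch is unique. Hence $z(s)=\psi(\lambda(s))$ while $u(s)\le u^*$. For the same reason, $f^{N+j-1}(z(s))$ has coordinate $\zeta_j$, computed from $\zeta=\lambda(s)$, in the whole range where \eqref{eq_shadow} holds. Now let $u(s)>u^*$. If $v_{q+1}(u(s))\le A/4$, then
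\[ \log|f^N(z(s))-y|\ge v_1(u^*)-1=d^Ng_p(\gamma(T^*))-1. \]
Otherwise, $\log|f^{N+q}(z(s))-y|\ge A/4-1$. By \eqref{eq_degree}, we have $|f(z)-y|\le r^{2dD_q}$ whenever $|z-y|\le r$ and $a_1\le r\le a^{1/3}$. So \eqref{eq_wait} forces $\log|f^N(z(s))-y|>A_1$. In both cases, $z(s)$ lies outside $\D_R$ by \eqref{eq_far}. The same is true of $\gamma(\phi(u(s)))$, and (c) follows.
\end{proof}

\begin{lem}[Choice of parameters]\label{lem_tuning}
Let $|\zeta_0-u_0|\le\pi$, and select one of the given rays that starts at $0$. The parameters $(\tau,y)$ can be chosen so that both of the following hold.
\begin{enumerate}
\item If the selected ray is a passive ray $\sigma$, then $\tilde\sigma(0)=0$. If it is the active ray, then $\psi(\zeta_0)=0$.
\item $y=y_0$. Alternatively, if $y_0=\sigma_1(s_0)$ for a passive ray $\sigma_1$ and $s_0\le T^*$, we may require instead that $L_y(\tilde\sigma_1(s_0))=e^{\zeta_0}$.
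\end{enumerate}
\end{lem}
\begin{proof}
Let $E$ and $\beta$ belong to the selected ray. Condition (a) says that $E(0)=\zeta^*$, where $\zeta^*$ is a continuous function of $(\tau,y)$ with $|\zeta^*-d^N\beta(0)|\le1$. By Lemma \ref{lem_surgery}(a), $\beta_\tau(0)=\beta(\tau)$. So \eqref{eq_E} gives $E(0)=d^N\beta(\tau)+e(\tau,y)$, with $e$ continuous and $|e|\le4$. Our conditions thus read
\[ \tau=\beta^{-1}\big(d^{-N}(\zeta^*-e)\big),\qquad\text{and}\qquad y=y_0\quad\text{or}\quad y=\tilde\sigma_1(s_0)-L^{-1}(e^{\zeta_0}), \]
where $L^{-1}$ is the branch fixing $0$. For large $N$, the right-hand sides define a continuous self-map of $\{|\tau|\le\tau_1\}\times\{|y-y_0|\le1\}$. Brouwer's theorem provides a fixed point.
\end{proof}

\section{Redirecting and enclosing rays}\label{sec_moves}

Our first operation changes the future of a ray $\gamma$ while hardly changing the ray itself: an iterate maps it onto a perturbation of another given ray. The same construction produces a ray $\xi$ that runs \emph{inwards} along $\gamma$.

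\begin{prop}[Redirection]\label{prop_redirect}
Let $p$ be admissible, with regular rays $\gamma,\sigma,\sigma_1,\sigma_2$. Suppose that one of $\gamma$ and $\sigma_1$ starts at $0$, and select it. Let $T>0$, $0<s_0<s_1$ and $\delta>0$. Then there are an admissible $f$ with $\|f-p\|<\delta$, an integer $n>1/\delta$, and regular rays $\tilde\gamma,\tilde\sigma_1,\tilde\sigma_2,\xi$ of $f$ with the following properties.
\begin{enumerate}
\item The rays $\tilde\gamma,\tilde\sigma_1,\tilde\sigma_2$ are $\delta$-close to $\gamma,\sigma_1,\sigma_2$, and the selected one still starts at $0$. The orbit of $\tilde\sigma_i(0)$ is $\delta$-close to that of $\sigma_i(0)$, for $i=1,2$.
\item The orbit of $\tilde\gamma(0)$ is $\delta$-close to the sequence
\[ \gamma(0),\ p(\gamma(0)),\ \dots,\ p^n(\gamma(0)),\ p(\sigma(s_0)),\ p^2(\sigma(s_0)),\ \dots. \]
\item Every point of $f^{n+1}(\tilde\gamma([0,T-\delta]))$ is $\delta$-close to $p(\sigma(s_0))$. For some $T'$ with $|T'-T|<\delta$, the point $f^{n+1}(\tilde\gamma(T'))$ is $\delta$-close to $p(\sigma(s_1))$.
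\item The ray $\xi$ contains a point that is $\delta$-close to $\gamma(0)$, and the orbit of $\xi(0)$ is $\delta$-close to the sequence
\[ \gamma(T),\ p(\gamma(T)),\ \dots,\ p^n(\gamma(T)),\ p(\sigma(0)),\ p^2(\sigma(0)),\ \dots. \]
\end{enumerate}
\end{prop}
\begin{proof}
Apply \S\ref{sec_funnel} with $\gamma$ active, $\sigma,\sigma_1,\sigma_2$ passive, $y_0:=\sigma(s_0)$, $T^*>s_1$, and a sufficiently small number in place of $\delta$. Choose $\zeta_0$ with $\Rea\zeta_0=u_0$ and $|\Ima\zeta_0|\le\pi$ so that $e^{\zeta_0}$ is perpendicular to $\sigma'(s_0)$. Fix the parameters by Lemma \ref{lem_tuning}, so that the arc
\[ \alpha:=L_y\circ\tilde\sigma\colon[0,T^*]\to\C \]
satisfies $\alpha(s_0)=e^{\zeta_0}$.

The arc $\alpha-\alpha(s_0)$ is as close as we wish, in $C^1$, to the embedded arc $\sigma-\sigma(s_0)$. On a fixed neighbourhood of $s_0$, it therefore lies within angle $\pi/6$ of the line spanned by $\sigma'(s_0)$, and its modulus is comparable to $|s-s_0|$. Elsewhere it is bounded away from $0$. It follows that $\alpha$ has a continuous logarithm $\lambda$ with $\lambda(s_0)=\zeta_0$ and
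\[ |\lambda(s)-u(s)|\le C,\qquad\text{where}\quad u(s):=\log(|s-s_0|+e^{u_0}), \]
and $C$ does not depend on $a_1$. So the arc $\psi\circ\lambda$ is defined on $[0,T^*]$, and
\begin{equation}\label{eq_merge}
f^{n+1}\circ\psi\circ\lambda=F\circ\alpha=f\circ\tilde\sigma.
\end{equation}
Since $f^{n+1}$ is locally injective along it, $\psi\circ\lambda$ is a regular arc of a ray.

Let $\tilde\gamma$ be any ray of $f$ from $\psi(\zeta_0)$. It begins with $\psi\circ\lambda|_{[s_0,T^*]}$. Its image under $L_y\circ f^n$ is a pre-ray that continues $\alpha$, and $f^{N-1}\circ F$ maps this pre-ray into $\Ray$. By \eqref{eq_far}, the continuation lies outside $\D_{r_1}$. By Lemma \ref{lem_prerays}(c), we can extend $\lambda$ and $u$ so that $u\colon[s_0,\infty)\to[u_0,\infty)$ is a homeomorphism and $|\lambda-u|\le3A\le\Lambda$. Proposition \ref{prop_funnel}(c) now shows that $\tilde\gamma$, reparametrised by $\phi\circ u$, is $\delta$-close to $\gamma$. Together with \ref{dis_passive}, this gives (a). Part (b) follows from Proposition \ref{prop_funnel}(b), \eqref{eq_merge} and \ref{dis_passive}.

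Let $0<\rho<s_1-s_0$ be fixed before $a_1$, and so small that $p\circ\sigma$ is $\delta/2$-close to $p(\sigma(s_0))$ on $[s_0,s_0+\rho]$. On $[s_0+\rho,s_1]$ we have $|u|\le\Lambda$, and hence $|\phi\circ u-T|<\delta$. So (c) follows from \eqref{eq_merge}, with $T':=\phi(u(s_1))$.

Let $\xi$ be any ray of $f$ from $\psi(\lambda(0))$. It follows $\psi\circ\lambda$, and so it contains $\tilde\gamma(0)$. Since $|u(0)|\le\Lambda$, the number $\phi(u(0))$ is as close to $T$ as we wish. Thus (d) follows in the same way as (b).

We have proved (a)--(d) for all rays of $f$ from the four starting points. By Observation \ref{obs_regular}, they hold for regular rays of a nearby admissible polynomial, and the selected ray still starts at $0$.
\end{proof}

The second operation surrounds a ray by two preimages of the ray from $0$. Say that a loop in $\Ch$ \emph{winds between} $x$ and $z$ if it lies in $\Ch\setminus\{x,z\}$ and is not null-homotopic there. Such a loop separates $x$ from $z$.

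\begin{prop}[Enclosure]\label{prop_enclose}
Let $p$ be admissible, with regular rays $\Gamma$ and $X$ such that $\Gamma(0)=0$, and let $\delta>0$. Then there are an admissible $f$ with $\|f-p\|<\delta$, regular rays $\tilde\Gamma$ and $\tilde X$ of $f$, and a zero $z_0$ of order two of some iterate $f^l$, with the following properties.
\begin{enumerate}
\item $\tilde\Gamma$ and $\tilde X$ are $\delta$-close to $\Gamma$ and $X$, and the orbit of $\tilde X(0)$ is $\delta$-close to that of $X(0)$.
\item $\tilde\Gamma$ starts at $0$ and contains no non-zero critical value of $f^l$.
\item The two lifts of $\tilde\Gamma$ under $f^l$ that start at $z_0$ form a loop through $\infty$ that winds between $\tilde X(0)$ and every $z$ with $\dist(z,X)\ge\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $y_0$ with $p(y_0)\notin\Gamma$, a small $T>0$, and then a much smaller $\delta'>0$. Apply \S\ref{sec_funnel} with $X$ active, $\Gamma$ passive, and $\delta'$ in place of $\delta$. By Lemma \ref{lem_tuning}, we may take $y=y_0$ and let the perturbed passive ray start at $0$. The polynomial $F$ is a square, say $F=G^2$. It has a zero $w_0$ of order two near such a zero of $p(y_0+\cdot\,)$, and $w_0$ is bounded away from $0$. Then $z_0:=\psi(\log w_0)$ is a zero of order two of $f^l$, where $l:=n+1$.

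By Observation \ref{obs_regular}, there are admissible $f_k\to f$ whose rays $\Gamma_k$ from $0$ satisfy Lemma \ref{lem_surgery}(b) and converge to a ray $\tilde\Gamma$ of $f$ from $0$. By \ref{dis_passive}, $\tilde\Gamma$ is $\delta'$-close to $\Gamma$. The square $f_k^l$ has a zero of order two near $z_0$, and $\Gamma_k$ has exactly two lifts $W_k^\pm$ from there. A square root of $f_k^l$ takes opposite values along these two lifts. By Lemma \ref{lem_lifts}, we may assume that they converge to lifts $W^\pm$ of $\tilde\Gamma$ from $z_0$. Let $W$ be the loop formed by $W^+$ and $W^-$.

The pre-rays $\alpha^\pm:=L_y\circ f^n\circ W^\pm$ satisfy $F\circ\alpha^\pm=\tilde\Gamma$ and $G\circ\alpha^+=-G\circ\alpha^-$. Since $\tilde\Gamma$ is injective, they are arcs that meet only at $w_0$. If $\delta'$ is small and $a_1$ is large, then by Lemma \ref{lem_lifts} each of them is as close as we wish to one of the finitely many lifts of $\Gamma$ under $p(y_0+\cdot\,)$. These lifts avoid $0$ and tend to infinity. Let $\lambda^\pm$ be the logarithms of $\alpha^\pm$ that start at $\log w_0$. Then there are $S$ and $C$, independent of $a_1$, such that $|\lambda^\pm|\le C$ on $[0,S]$ and $\alpha^\pm$ lies outside $\D_{r_1}$ afterwards. By Lemma \ref{lem_prerays}(c), there are continuous non-decreasing functions $u^\pm$, vanishing on $[0,S]$, with $|\lambda^\pm-u^\pm|\le3A$. So Proposition \ref{prop_funnel}(c) applies to $W^\pm$.

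Follow $\lambda^+$ and $\lambda^-$ until each first meets the line $\Rea\zeta=u^*-\Lambda/2$, and join the two ends by a vertical segment. We obtain the boundary of a Jordan domain $\Omega$, whose closure lies in $\mathcal N\cap\{|\Ima\zeta|\le3A\}$ by convexity. By Proposition \ref{prop_funnel}, every point of $\psi(\overline\Omega)$ is $\delta'$-close to a point of $X$. Moreover, the loops $W$ and $\psi(\partial\Omega)$ agree except for parts that are $2\delta'$-close to $\infty$.

The domain $\Omega$ contains a point $\lambda_0$ with $\Rea\lambda_0=A$. Put $x:=\psi(\lambda_0)$. This point is $\delta'$-close to $X(\phi(A))$, where $|\phi(A)-T|<\delta'$; in particular, it is not $2\delta'$-close to $\infty$. If $\dist(z,X)\ge\delta$, then $W$ is homotopic to $\psi(\partial\Omega)$ in $\Ch\setminus\{x,z\}$, and hence winds between $x$ and $z$.

Let $\tilde X$ be any ray of $f$ from $x$. Its image under $L_y\circ f^n$ is a pre-ray that starts on the circle of radius $a$. Let $\lambda$ be its logarithm starting at $\lambda_0$. By Lemma \ref{lem_prerays}(a) and (b), we can apply Proposition \ref{prop_funnel}(c) with $u:=\Rea\lambda$. So $\tilde X$ is $\delta'$-close to a parametrisation of $X([\phi(A),\infty))$. As $T$ is small, it is $\delta$-close to $X$ after reparametrisation. The orbit of $x$ is $\delta$-close to that of $X(0)$, by Proposition \ref{prop_funnel}(b) up to time $n$ and by \eqref{eq_outside} afterwards.

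Finally, choose points $x_k\to x$ whose rays for $f_k$ are regular. By Observation \ref{obs_regular}, we may assume that these rays converge to a ray of $f$ from $x$. For large $k$, the polynomial $f_k$ has all the required properties.
\end{proof}

\section{Passing to the limit}\label{sec_limit}

Consider the complete metric space of \emph{triples} $(f,\Gamma,X)$, where $f$ is entire with $\|f\|<\infty$, and $\Gamma,X\colon[0,\infty]\to\Ch$ are continuous. We use the norm in the first entry and the uniform chordal distance in the others. A triple is a \emph{configuration} if $f$ is an admissible polynomial, $\Gamma$ and $X$ are regular rays of $f$, and $\Gamma(0)=0$. Its \emph{marked orbit} is the orbit of $X(0)$.

Applying Observation \ref{obs_regular} to $(z^{d_0/2}+2)^2$, we obtain a configuration $(f_0,\Gamma_0,X_0)$. From now on we only consider triples with $\|f-f_0\|<1$. Choose $r_*$ so that $|f|<r_*$ on the unit disc for all of these. For each integer $j\ge1$ and each open interval $\Delta\subset(0,\infty)$ with rational endpoints, consider the following conditions on a triple.
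\begin{itemize}[leftmargin=4em]
\item[(A$_j$)] $\Gamma$ and $X$ are finite on $[0,j]$, and $X(s)\ne X(s')$ whenever $s,s'\in[0,j]$ and $|s-s'|\ge1/j$.
\item[(R$_j$)] There is $n\ge j$ with $f^n(\Gamma([0,j]))\subset\D_{r_*}$.
\item[(N$_{j,\Delta}$)] There are $n\ge j$ and $s\in\Delta$ with $f^n(X(s))\in\D_{r_*}$.
\item[(S$_j$)] If $f$ is the square of an entire function and $\Gamma$ is a path to infinity from $0$, then for some $l$ the set $f^{-l}(\Gamma)\cup\{\infty\}$ contains a loop that winds between $X(0)$ and every $z$ with $\dist(z,X)\ge1/j$.
\end{itemize}

\begin{prop}[Each condition can be met]\label{prop_dense}
Let a configuration $(p,\Gamma,X)$, one of these conditions, and $\eta>0$ be given. Then there is a configuration at distance less than $\eta$ from $(p,\Gamma,X)$, whose marked orbit is $\eta$-close to the given one, and which has a neighbourhood in which every triple satisfies the condition.
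\end{prop}
\begin{proof}
The first three conditions are open, and every configuration satisfies (A$_j$). Below, $\delta$ is always taken sufficiently small.

For (R$_j$), apply Proposition \ref{prop_redirect} with $\gamma=\sigma=\Gamma$ and $\sigma_1=\sigma_2=X$, selecting $\gamma$. Take $T:=j+1$, and $s_0$ with $|\Gamma(s_0)|<1$. By part (c), the configuration $(f,\tilde\gamma,\tilde\sigma_1)$ is as required.

For (N$_{j,\Delta}$), we apply that proposition twice. First take $\gamma=\sigma_1=\Gamma$ and $\sigma_2=X$, and select $\sigma_1$. Choose $T$ so large that the whole orbit of $\Gamma(T)$ is $\eta/8$-close to $\infty$, and let $\sigma(s):=\Gamma(T+s)$. We obtain a configuration $(p_1,\Gamma_1,X_1)$ that is as close to the given one as we wish, and whose marked orbit is too. By part (d), $p_1$ has a regular ray $\xi$ such that the whole orbit of $\xi(0)$ is $\eta/4$-close to $\infty$, and $|\xi(s_1)|<1$ for some $s_1>0$. For small $s_0\in(0,s_1)$, the orbit of $\xi(s_0)$ is also $\eta/4$-close to $\infty$.

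Now apply the proposition to $p_1$, with $\gamma=X_1$, $\sigma=\xi$ and $\sigma_1=\sigma_2=\Gamma_1$, selecting $\sigma_1$. Use these $s_0$ and $s_1$, and take $T\in\Delta$. By part (c), the configuration $(f,\tilde\sigma_1,\tilde\gamma)$ satisfies (N$_{j,\Delta}$). By part (b), its marked orbit follows that of $X_1(0)$ up to time $n>1/\delta$, and after that time both orbits are $\eta/3$-close to $\infty$.

For (S$_j$), apply Proposition \ref{prop_enclose} with $\delta<1/(3j)$, and let $W$ be the resulting loop. Suppose that triples $(f_k,\Gamma_k,X_k)$ violate (S$_j$) and converge to $(f,\tilde\Gamma,\tilde X)$. Then $f_k=h_k^2$ for an entire function $h_k$, and $\Gamma_k$ is a path to infinity from $0$. Passing to a subsequence, we may assume that $G_k:=h_k\circ f_k^{l-1}$ converges locally uniformly to a polynomial square root $G$ of $f^l$. By Lemma \ref{lem_lifts}, we may also assume that continuous square roots $\sqrt{\Gamma_k}$ converge uniformly.

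The function $G_k$ has a zero $z_k\to z_0$. Since $f_k$ and $h_k$ have order at most $1/4$, both paths $\pm\sqrt{\Gamma_k}$ have lifts under $G_k$ from $z_k$. These form a loop $W_k$ in $f_k^{-l}(\Gamma_k)\cup\{\infty\}$. By Lemma \ref{lem_lifts}, its two halves converge along a subsequence to two different lifts of $\tilde\Gamma$ under $f^l$ from $z_0$. There are only two such lifts, so $W_k\to W$. For large $k$, the loop $W_k$ therefore winds between $X_k(0)$ and each point of the compact set $\{z:\dist(z,X)\ge\delta\}$. This set contains every $z$ with $\dist(z,X_k)\ge1/j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(b)]
Multiply the given gauge by a constant less than $1/2$, so that $\eps_0\le1/4$. By \eqref{eq_gauge}, every transcendental function of finite norm for the new gauge belongs to the original class $\mathcal G(\eps)$.

List the countably many conditions in a sequence. By Proposition \ref{prop_dense}, we can choose configurations $(f_k,\Gamma_k,X_k)$, and nested closed balls about them of radius less than $2^{-k}$, such that the $k$-th condition holds throughout the $k$-th ball. We can also ensure that the $k$-th marked orbit is $2^{-k}$-close to the previous one. The limit $(f,\Gamma,X)$ satisfies all the conditions.

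By (A$_j$), $\Gamma$ and $X$ are paths to infinity, and $X$ is injective; also $\Gamma(0)=0$. The orbit of $x:=X(0)$ is a uniform limit of sequences that tend to infinity, so $x\in I(f)$. In particular, $f$ is non-constant, and it is a square by Hurwitz's theorem. By (R$_j$), no point of the unbounded set $\Gamma$ escapes. Hence $f$ is transcendental.

Let $K$ be the component of $I(f)$ containing $x$. The loops in (S$_j$) contain no escaping points, so $K\subset X$. Thus $K$ corresponds to an interval of parameters of $X$. By (N$_{j,\Delta}$), for each $j$ the open set
\[ \{s>0: f^n(X(s))\in\D_{r_*}\text{ for some }n\ge j\} \]
is dense. By Baire's theorem, the parameters of non-escaping points are dense in $(0,\infty)$. Therefore $K=\{x\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(a)]
Let $\sum\eps_n<\infty$ and $f\in\mathcal G(\eps)$. Choose $R_0$ large, with $M(r,f)>r$ for $r\ge R_0$, and put
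\[ R_{n+1}:=M(R_n,f),\qquad\delta_n:=\max_{R_n\le r\le R_{n+1}}\frac{\log\log M(r,f)}{\log r}. \]
By \cite[Theorem 1.1]{RS13}, if $\sum\delta_n<\infty$, then the set $\{z:|f^n(z)|\ge R_n\text{ for all }n\}$ is a so-called spider's web. By \cite{RS12}, this implies that $I(f)$ is connected and unbounded. So it suffices to show that $\sum\delta_n<\infty$.

For large $n$, we have $\delta_n\le\eps(R_n)$ and $\log R_n\ge n^4$. Call such an index \emph{bad} if $\delta_n>n^{-2}$. For a bad index,
\[ \log\log R_{n+2}\ge n^{-2}\log R_n\ge\sqrt{\log R_n}. \]
If $n_1<\dots<n_5$ are large bad indices, then applying this to $n_1$ and $n_3$ gives $\log R_{n_5}\ge R_{n_1}$. So each large value of $\log^*R_n$ is taken by at most four bad indices. Hence $\sum\delta_n$ converges, by comparison with $\sum n^{-2}+4\sum\eps_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_zero}]
Apply Theorem \ref{thm_main}(b) with $\eps_n:=1/(n+1)$. The resulting function $f$ has order zero. Let $\{x\}$ be a component of $I(f)$. Then $x$ lies in the Julia set, since the escaping points of the Fatou set form an open set. If $f^n(z)=x$, then $f^n$ maps the component of $I(f)$ containing $z$ into $\{x\}$, so that component is $\{z\}$. As $f$ omits no value and $x$ is not periodic, the backward orbit of $x$ is infinite. It is therefore dense in the Julia set.
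\end{proof}

\end{document}
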